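# Hypoellipticity without Levi Conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the linear differential operators with smooth complex coefficients that remain microlocally $C^\infty$-hypoelliptic under every pseudodifferential perturbation of lower order. No assumption is made on the order, the dimension or the characteristic set. Besides the classical examples of principal type, the class contains operators with effectively hyperbolic double characteristics, whose loss of derivatives can be arbitrarily large.

## 1. Introduction

This paper determines when the regularity of the solutions of a linear equation is guaranteed by its principal symbol alone. We consider an arbitrary operator
$$P=\sum_{|\alpha|\le m}a_\alpha(x)D^\alpha,\qquad D=-i\partial,\quad m\ge1,$$
with complex $C^\infty$ coefficients in an open set $\Omega\subset\mathbb R^n$, and with principal symbol $p$. A zero $\varrho\in T^*\Omega\setminus0$ of $p$ is a *simple* characteristic if $dp(\varrho)\ne0$, and a *multiple* one otherwise.

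The operator is *microhypoelliptic* if $WF(Pu)=WF(u)$ for all $u\in\mathcal D'(\Omega)$. It *loses $\gamma$ derivatives at $\varrho$* if
$$(\mathrm{He})_\gamma\qquad \forall s\in\mathbb R,\ \forall u\in\mathcal D'(\Omega):\quad Pu\in H^s\text{ at }\varrho\ \Longrightarrow\ u\in H^{s+m-\gamma}\text{ at }\varrho .$$

For operators of principal type the lower order terms play no role. The criterion goes back to Treves [19] (see also [8, Ch. 26]):

> **(H1)** For every $c\in\mathbb C$ and every nonconstant integral curve of $H_{\operatorname{Re}(cp)}$ in $\{\operatorname{Re}(cp)=0\}$, however short, $\operatorname{Im}(cp)$ neither changes sign nor vanishes identically on the curve.

At multiple characteristics the theory is built on conditions on the lower order terms. Sjöstrand [18] and Boutet de Monvel [2] obtain the minimal loss when the subprincipal symbol avoids the spectrum of a localized operator. When this fails, further conditions appear, as shown by Helffer [6], Parenti and Parmeggiani [17] and, for Grushin operators, Mughetti [14]. The loss can then be arbitrarily large (Kohn [12]), and hypoellipticity can fail altogether (Bove, Mughetti and Tartakoff [3]). These results concern particular geometries, and they leave open which principal symbols need such Levi conditions at all.

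For the Cauchy problem with double characteristics the answer is effective hyperbolicity, by the theorems of Ivrii and Petkov [9], Iwasaki [10] and Nishitani [16]. We prove the counterpart for hypoellipticity. The relevant condition is the following.

> **(H2)** At every multiple characteristic $\varrho$ there is $c\in\mathbb C$ such that:
>
> 1. the quadratic Taylor polynomial $q$ of $cp$ at $\varrho$ is real and has exactly one positive eigenvalue, and the linear vector field $H_q$ has a nonzero real eigenvalue;
> 2. for some vector $\theta$ with $q(\theta)>0$, one has $\operatorname{Im}(cp)\,\partial_\theta\operatorname{Re}(cp)\le0$ on $\{\operatorname{Re}(cp)=0\}$ near $\varrho$.

The first requirement is effective hyperbolicity. The second says that the imaginary part has opposite signs on the two nappes of the characteristic cone of the real part.

Theorem 2.1 states that *$P$ is microhypoelliptic for all pseudodifferential lower order terms if and only if (H1) and (H2) hold*, and that the loss is then finite. Thus Levi conditions are unavoidable at every characteristic of multiplicity at least three, and at every double characteristic of Grushin type. On the other hand,
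$$(D_t+it^2D_x)^2-t^2D_x^2+Q \tag{1.1}$$
has the same characteristic manifold as the Grushin operators in the plane. It is hypoelliptic and locally solvable for every first order differential operator $Q$, with a loss that is unbounded as $Q$ varies.

The mechanism is as follows. Four half-trajectories meet at a hyperbolic double point, and on each of them the imaginary part selects the direction in which regularity travels. Under (H2) regularity arrives along one half of each axis. This leaves no forbidden values of $z$, since a nonzero solution of $(yD_y-z)u=0$ and its Fourier transform cannot both vanish on a half-line.

Several ingredients come from earlier work. The weight in Proposition 2.5 is Nishitani's [16]. The root condition in Lemma 2.4 is a smooth form of the partial microhyperbolicity of Kashiwara and Kawai [11]. Propagation for complex symbols with multiple characteristics was studied by B. Lascar, R. Lascar and Lerner [13], and propagation near a hyperbolic fixed point by Bony, Fujiié, Ramond and Zerzeri [1]. Pencils of quadratic forms were applied to nonsolvability by Müller [15].

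Section 2 contains the main theorem and the proof of sufficiency, Section 3 the proof of necessity, and Section 4 the examples. Appendix I collects the propagation estimates and Appendix II the facts on quadratic forms.

## 2. The general case

We write $\Psi^k$ for the properly supported operators with symbols in $S^k_{1,0}$, and $\|\cdot\|_s$ for Sobolev norms. For cutoff functions, $\chi\prec\chi_1$ means that $\chi_1=1$ near $\operatorname{supp}\chi$. We use the semiclassical calculus of [20], and *negligible* means $O(h^\infty)$.

**Theorem 2.1.** *The following are equivalent.*

* **(a)** *$P+Q$ is microhypoelliptic for every $Q\in\Psi^{m-1}$.*
* **(b)** *For every $Q\in\Psi^{m-1}$ and every $\varrho$, $P+Q$ satisfies $(\mathrm{He})_\gamma$ at $\varrho$ for some finite $\gamma$.*
* **(c)** *$P+Q$ is microhypoelliptic for every differential operator $Q$ of order $<m$, with the following uniformity. If $\mathcal B$ is a bounded subset of a finite dimensional space of such operators, $\chi\prec\chi_1$ and $s,N\ge0$, there are $K,C$ with*
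$$\|\chi u\|_s\le C\big(\|\chi_1(P+Q)u\|_K+\|\chi_1u\|_{-N}\big),\qquad u\in C^\infty,\ Q\in\mathcal B. \tag{2.1}$$
* **(d)** *$p$ satisfies (H1) and (H2).*

*In this case $P+Q$ is also locally solvable in $C^\infty$ for every differential operator $Q$ of order $<m$.*

For a single $Q$, (2.1) follows from hypoellipticity by the closed graph theorem. We do not know whether the uniformity in (c) can be omitted.

Clearly (b) implies (a). We prove (a)⇒(c) and (d)⇒(b) here, and (c)⇒(d) and the solvability in Section 3. Each condition is unchanged when $P$ is replaced by a nonzero multiple or by $P^*$, because $u\mapsto\overline{P\bar u}$ has principal symbol $(-1)^m\bar p$.

**Lemma 2.2.** *If $P+Q$ is hypoelliptic for all $Q\in\Psi^{m-1}$, then (2.1) holds.*

**Proof.** Write the elements of $\mathcal B$ as $Q_z=\sum z^kA_k$. If (2.1) fails, there are bounded $z_j$ and functions $v_j=\chi_1u_j$ such that $v_j\to0$ in $H^{-N}$, $(P+Q_{z_j})v_j\to0$ in $C^\infty$ near $\operatorname{supp}\chi$, and $\|\chi v_j\|_s\to\infty$.

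The part of $v_j$ or $\chi v_j$ in any fixed frequency ball tends to zero in all Sobolev norms, and each $v_j$ is in $C_0^\infty$. We can therefore choose inductively a subsequence and radii $R_{j+1}\ge4R_j$ such that:

* the two convergences to zero are summable;
* the parts of $v_j$ and $\chi v_j$ with frequencies outside the shell $2R_j\le|\xi|\le R_{j+1}$ have $H^j$ norm at most $2^{-j}$.

Take $\zeta(\xi)\in S^0_{1,0}$ equal to $z_j$ on the $j$-th shell. Put $Q=\sum A_k\zeta^k(D)$, made properly supported, and $u=\sum v_j$. Then $(P+Q)u$ is smooth near $\operatorname{supp}\chi$. But the part of $\chi u$ in the $j$-th shell has $H^s$ norm $\|\chi v_j\|_s+O(1)$, so $\chi u\notin H^s$. ∎

### The geometry of a double point

Write $p=f+ig$, and suppose that (H1) holds near a point where $f=0$ and $df\ne0$. In a flow box, $g$ has a definite sign on each integral curve of $H_f$ in $\{f=0\}$, and by continuity this sign is the same on neighbouring curves. So exactly one of $g\ge0$ and $g\le0$ holds locally on $\{f=0\}$. We call this *the sign of $g$*. It is locally constant.

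At a multiple characteristic $\varrho$, with quadratic Taylor polynomial $q$, set
$$p_r(X)=r^{-2}p(\varrho+rX),\qquad p_0=q. \tag{2.2}$$
This family is smooth up to $r=0$. If $\operatorname{Re}q(X_0)=0$ and $d\operatorname{Re}q(X_0)\ne0$, then $\{\operatorname{Re}p_r=0\}$ is a connected hypersurface in a fixed box around $X_0$ for small $r$. Hence $g$ has a *sign in the direction $X_0$*, which is locally constant in $X_0$.

**Lemma 2.3.** *Assume (H1), and let $q$ be real. Then (H2) holds at $\varrho$ with $c=1$ or $c=-1$ if and only if*

> **(S)** *in some linear symplectic coordinates $q=\nu y_1\eta_1+q'(Y')$ with $\nu\neq0$, and $g$ has opposite signs in the two directions of the $y_1$-axis, and also in the two directions of the $\eta_1$-axis.*

*In that case, after replacing $p$ by $\pm p$, we have near $\varrho$*
$$f=\alpha\beta-f_1(Y'),\qquad f_1\ge0,\qquad \alpha g\le0\ \text{ and }\ \beta g\le0\ \text{ on }\{f=0\}. \tag{2.3}$$
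*Here $\alpha,\beta$ are real and vanish at $\varrho$, and their differentials there are nonzero multiples of $dy_1,d\eta_1$.*

**Proof.** Assume (H2), say with $c=1$, and let $v_\pm$ be eigenvectors of $H_q$ for the real eigenvalues $\pm\nu$. They are $q$-isotropic and their span meets $\ker q$ trivially. Since $q$ has only one positive eigenvalue, $q(v_+,v_-)\ne0$ and $q(\theta,v_\pm)\ne0$. The first relation shows that the span is an invariant symplectic plane, which gives the splitting of $q$. The second shows that $\partial_\theta f$, and hence $g$, has opposite signs in the directions $v_\pm$ and $-v_\pm$.

Assume (S). The Morse lemma with parameters gives coordinates $(\alpha,\beta,Y')$ in which $f=\alpha\beta-f_1(Y')$. In a box where $|\alpha|,|\beta|<\delta$ and $|f_1|<\delta^2$, each of the four sets $\{f=0,\pm\alpha>0\}$ and $\{f=0,\pm\beta>0\}$ is connected. So $g$ has a sign on each of them.

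By (S) we can change the signs of $\alpha,\beta$ so that, on $\{f=0\}$, the sign of $g$ is $-\operatorname{sgn}\alpha$ where $\alpha\ne0$ and $-\operatorname{sgn}\beta$ where $\beta\ne0$. Renaming $f_1$, we then have $f=\pm(\alpha\beta-f_1)$. In the second case we replace $(p,\alpha,\beta)$ by $(-p,-\alpha,-\beta)$. The two expressions for the sign must agree, so $\alpha\beta\ge0$ on $\{f=0\}$, that is, $f_1\ge0$. This proves (2.3).

Finally, (2.3) gives (H2) if we take $\theta$ in the $(y_1,\eta_1)$-plane with $\partial_\theta\alpha=\partial_\theta\beta=1$ at $\varrho$. ∎

**Lemma 2.4.** *Under (H1) and (H2) there are symplectic coordinates $(t,\tau,Y)$, centred at the multiple characteristic $\varrho$, in which*
$$p=e\cdot(\tau^2-2ia\tau-k-ib),\qquad e\ne0.$$
*Here $a,b,k$ are real functions of $(t,Y)$ and, for some $c>0$,*
$$a\ge0,\qquad k\ge0,\qquad b^2\le4a^2k,\qquad \Theta:=k+a^2\ge ct^2. \tag{2.4}$$
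*All multiple characteristics near $\varrho$ lie in $\{t=\tau=0\}$.*

**Proof.** Use (2.3) and complete $t=\pm(\alpha-\beta)$ to symplectic coordinates. Choose the sign so that $\partial_\tau\alpha=\partial_\tau\beta>0$. Then $\partial_\tau^2p(\varrho)>0$. Also $|t|\le C|df|$, since $\partial_\alpha f=\beta$ and $\partial_\beta f=\alpha$. The Malgrange preparation theorem, with $\varepsilon$ as an extra variable, gives
$$p_\varepsilon:=p-i\varepsilon(\alpha+\beta)=e\cdot(\tau-\lambda_1)(\tau-\lambda_2),\qquad e(0)>0.$$

Fix a small $\delta$. Take $Y$, $t\neq0$ and $\varepsilon>0$ much smaller, and let $\tau$ run through $[-\delta,\delta]$. The function $f$ is strictly convex in $\tau$ and positive at the endpoints, and $f\le-t^2/4$ at the zero of the increasing function $\alpha+\beta$. So $f$ has exactly two zeros. By (2.3), $\operatorname{Im}p_\varepsilon$ is positive at the first and negative at the second. Therefore $\arg p_\varepsilon$ increases by nearly $2\pi$.

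The factor $e$ contributes little to this increase. Each factor $\tau-\lambda_j$ contributes less than $\pi$ in modulus, with the sign of $\operatorname{Im}\lambda_j$. Hence both roots lie in the upper half-plane. By continuity, $\operatorname{Im}\lambda_j\ge0$ for $\varepsilon=0$ and all small $(t,Y)$.

Keep $t$, and make a symplectic change of coordinates replacing $\tau$ by $\tau-\operatorname{Re}(\lambda_1+\lambda_2)/2$. The roots become $\sigma+ia_1$ and $-\sigma+ia_2$, with $a_j\ge0$. Thus
$$2a=a_1+a_2,\qquad k=\sigma^2+a_1a_2,\qquad b=\sigma(a_1-a_2),$$
which gives the first three inequalities in (2.4). Glaeser's inequality for the nonnegative functions $k$ and $\Theta\pm b$ gives
$$|dk|+|db|+|d\Theta|\le C\sqrt\Theta. \tag{2.5}$$
At $\tau=0$ we obtain $|t|\le C|dp|\le C'\sqrt\Theta$. The last assertion follows from $|t|\le C|dp|$ and $\operatorname{Re}\partial_\tau(p/e)=2\tau$. ∎

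### The a priori estimate

Compose $a,b,k$ with smooth maps of the $t$-line and of the $Y$-space into small neighbourhoods of $0$, equal to the identity near $0$. We may then assume that $a,b,k$ have bounded derivatives and satisfy (2.4) and (2.5) everywhere, except that $\Theta\ge ct^2$ is required only for $|t|<t_0$.

Let $\mathsf a,\mathsf b,\mathsf k$ be their semiclassical Weyl quantizations in $Y$, and put
$$T=hD_t,\qquad P_0=T^2-i(\mathsf aT+T\mathsf a)-\mathsf k-i\mathsf b,\qquad P_1=P_0+hR.$$
Here $R=\chi_0(t)r^w$, with $\chi_0\in C_0^\infty(-t_0,t_0)$ and $r$ bounded in $C_0^\infty$. After conjugation by a Fourier integral operator and multiplication by an elliptic factor, $h^m(P+Q)$ has the form $P_1$ microlocally near $\varrho$.

**Proposition 2.5.** *Let $\psi=|Y|^2/(1+|Y|^2)$. There are $\varepsilon>0$ and $M$ with the following property. For every $\Lambda\ge1$, with $E=(h^{\varepsilon\Lambda\psi})^w$ and $h$ small enough,*
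$$\|h^{\Lambda t}Ev\|\le Ch^{-M-2}\|h^{\Lambda t}EP_1v\|,\qquad v\in\mathcal S,\quad \operatorname{supp}v\subset\{|t|<t_0\}.$$

**Proof.** Until the last step, constants are independent of $M$ and $\Lambda$, and $h$ is small in terms of both. Put
$$\ell=\log(1/h),\quad \omega=(t^2+Mh)^{1/2},\quad w=(\omega+t)^{-M}h^{\Lambda t},\quad \kappa=Mh/\omega+\Lambda h\ell .$$
Then $wTw^{-1}=T-i\kappa$, and
$$h\le\omega^2/M,\quad h/\omega\le\kappa/M,\quad \kappa\le2\omega,\quad|\kappa'|\le\kappa/\omega,\quad\omega^2\le4(t^2+\kappa^2). \tag{2.6}$$

*The principal part.* The operator $P_w=wP_0w^{-1}$ has the same form as $P_0$, with $\mathsf a,\mathsf k$ replaced by $\tilde{\mathsf a}=\mathsf a+\kappa$ and $\tilde{\mathsf k}=\mathsf k+2\kappa\mathsf a+\kappa^2$. Multiplying out gives the exact identity
$$-\operatorname{Im}\big((T+i\tilde{\mathsf a})P_w\big)=T\tilde{\mathsf a}T+\operatorname{Re}(T\mathsf b+\tilde{\mathsf a}\tilde{\mathsf k})-\tfrac h2\partial_t(\tilde{\mathsf k}+\tilde{\mathsf a}^2)-\tfrac1{2i}[\mathsf a,\mathsf b].$$
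The right side equals $\mathcal E_0+\mathcal E_1-\mathcal E_2$, where
$$\begin{aligned}
\mathcal E_0&=T\mathsf aT+\operatorname{Re}(T\mathsf b+\mathsf{ak}),\\
\mathcal E_1&=T\kappa T+\kappa(\mathsf k+2\mathsf a^2+3\kappa\mathsf a+\kappa^2),\\
\mathcal E_2&=\tfrac h2\partial_t(\mathsf k+\mathsf a^2+4\kappa\mathsf a+2\kappa^2)+\tfrac1{2i}[\mathsf a,\mathsf b].
\end{aligned}$$

For fixed $t$, with norms taken in the remaining variables, let
$$N(v)^2=\|Tv\|^2+\langle(\mathsf k+\mathsf a^2)v,v\rangle+\omega^2\|v\|^2.$$
For large $M$, the sharp Gårding inequality together with (2.4) and (2.6) gives $\langle\mathcal E_1v,v\rangle\ge c\int\kappa N(v)^2dt$. It also gives
$$\|Tv\|+\omega\|v\|+\|s^wv\|\le CN(v) \tag{2.7}$$
for each fixed symbol $s(t,Y)$ with $|s|\le C\sqrt\Theta$.

Modulo $O(h^2)$, the Weyl symbol of $\mathcal E_0$ is $a\tau^2+b\tau+ak$, which is nonnegative by (2.4). The Fefferman–Phong inequality gives $\mathcal E_0\ge-Ch^2(1+T^2)$.

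By (2.5), estimate (2.7) applies to $s=\partial_t\Theta$, $s=\{a,b\}$ and $s=a$. For fixed $t$, the errors coming from $\mathcal E_0$ and $\mathcal E_2$ are therefore at most
$$C\Big(\frac h\omega+\frac{h^2}{\omega^2}+\frac{h\kappa}{\omega^2}+\frac{h\kappa^2}{\omega^3}\Big)N(v)^2\le\frac CM\,\kappa N(v)^2 .$$
Since $\|(T-i\tilde{\mathsf a})v\|\le CN(v)$, we conclude for large $M$ that
$$\int\kappa N(v)^2dt\le C\int\kappa^{-1}\|P_wv\|^2dt. \tag{2.8}$$

*The tangential weight.* Each derivative of $h^{\pm\varepsilon\Lambda\psi}$ costs a factor $O(\ell)$. The symbolic calculus shows that $E$ is invertible, that $E^{-1}$ has leading symbol $h^{-\varepsilon\Lambda\psi}$, and that
$$EP_0E^{-1}=P_0+\varepsilon\Lambda h\ell\,(s_1^w+s_2^wT)+O(h^{3/2})+O(h^{3/2})T.$$
Here $s_1,s_2$ are constant multiples of $\{\psi,k+ib\}$ and $\{\psi,a\}$, and the remainders act only in $Y$. By (2.5), $|s_1|\le C\sqrt\Theta$. After conjugation by $w$, the additional terms applied to $v$ are bounded by $(C\varepsilon+o(1))\kappa N(v)$. They are absorbed in (2.8) for small $\varepsilon$.

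*The lower order term.* Modulo a negligible operator, $ERE^{-1}$ has the same form as $R$, with symbol $r+o(1)$. Its operator valued kernel in $t,t'$ is bounded by $C_jh^{-1}\langle(t-t')/h\rangle^{-j}$ for every $j$.

Let $\tilde w=\kappa^{-1/2}w$. The ratio $\tilde w(t)/\tilde w(t')$ is $1+o(1)$ for $|t-t'|\le h^{2/3}$, and is polynomially bounded in $1/h$ for $|t|,|t'|<t_0$. Schur's lemma gives $\|\tilde wERE^{-1}\tilde w^{-1}\|\le C$ on functions supported in $|t|<t_0$. So $hR$ contributes to the right side of (2.8) at most
$$Ch^2\int\kappa^{-1}\|v\|^2dt\le CM^{-2}\int\kappa\omega^2\|v\|^2dt.$$
This is absorbed for $M$ large, independently of $\Lambda$.

Thus (2.8) holds with $wEP_1E^{-1}w^{-1}$ in place of $P_w$. Apply it to $wEv$, and use $\kappa\ge ch$, $\omega^2\ge h$ and $ch\le\omega+t\le C$. ∎

**Proof that (d) implies (b).** Away from multiple characteristics we use Corollary A.2. At a multiple characteristic, suppose that $\|u\|=O(h^{-N})$ and that $P_1u=O(h^s)$ microlocally in a neighbourhood $\mathcal U$ of $0$. By Corollary A.2, $u=O(h^{s-1})$ at every point of $\mathcal U$ with $(t,\tau)\ne0$.

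Take $v=\chi_1(t)\chi_2(T)\chi_3^wu$, where $\chi_1(t)\chi_2(\tau)\chi_3(Y)$ is supported in $\mathcal U$ and equals $1$ near $0$. On $\operatorname{supp}d\chi_3$ we have $\psi\ge\delta>0$. Choose $\Lambda$ with $\varepsilon\Lambda\delta\ge s+N+1$, and then shrink $\operatorname{supp}\chi_1$ into $\{|t|<1/\Lambda\}$.

The commutator of $P_1$ with the cutoff is $O(h)$. It is microsupported where either $(t,\tau)\neq0$ or $\psi\ge\delta$. Hence $EP_1v=O(h^s)$, and $EP_1v$ is negligible for $|t|\ge1/\Lambda$. Proposition 2.5 gives $Ev=O(h^{s-M-4})$. Since $\psi(0)=0$, we get $u=O(h^{s-M-5})$ at $0$.

A fixed distribution in $H^s$ at $\varrho$ is $O(h^s)$ at $\varrho$, and a distribution that is $O(h^s)$ at $\varrho$ belongs to $H^{s-1}$ there. As $M$ does not depend on $s$ or $u$, this proves $(\mathrm{He})_\gamma$ with $\gamma=M+6$. ∎

## 3. Necessary conditions

Throughout this section we assume (c), and we work near $x=0$.

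Given $\mathcal B$ and $k\ge0$, (2.1) yields $\|v\|_k\le C\|(P+Q)v\|_K$ for $v\in C_0^\infty(\Omega_0)$, where $\Omega_0$ is a small ball. Indeed, $\|v\|_{-1}$ can be absorbed when the support is small. By the Hahn–Banach theorem and (c) for the adjoints, for every $\phi\in\mathcal S$ there is $u$, smooth in $\Omega_0$, with
$$(P+Q)^*u=\phi\ \text{ in }\Omega_0,\qquad\|u\|_{-K}\le C\|\phi\|_{-k},\qquad\|u\|_j\le C_j\|\phi\|_{K_j}\quad(j\ge0). \tag{3.1}$$
The bounds are uniform in $Q\in\mathcal B$. Here we have cut off $u$ and shrunk $\Omega_0$. Exchanging $P$ and $P^*$ proves the solvability statement of Theorem 2.1.

### 3.1 Simple characteristics

We use three classical results.

* If $P$ and $P^*$ are locally solvable, condition (P) holds locally: for nonvanishing homogeneous $e$, $\operatorname{Im}(ep)$ does not change sign on null bicharacteristics of $\operatorname{Re}(ep)$ [8, Cor. 26.4.8].
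* If $\{f,g\}=0$ on $\{p=0\}$, and $H_f$, $H_g$ and the radial field are independent at a characteristic point, then $P$ is microlocally equivalent there to $D_1+iD_2$ at $(0,e_n)$, with $n\ge3$ [8, §26.2]. In particular it is not microhypoelliptic.
* Assume (P). Consider a compact arc in $\{p=0\}$ that projects injectively to the cosphere bundle and whose tangent is a complex multiple of $H_p\ne0$. There is $u$ such that $WF(u)$ is the cone over the arc and $WF(Pu)$ is the cone over its endpoints [8, §26.7].

**Lemma 3.1.**

1. *If $n\le2$, $p$ does not vanish on any piece of a conic Lagrangian manifold.*
2. *$df$ and $dg$ are linearly dependent at every zero of $p$.*
3. *For each $c$, (H1) holds near every point where $H_{\operatorname{Re}(cp)}$ is not a multiple of the radial field.*

**Proof.** 1. Such a piece contains an open part of a fibre, or of the conormal bundle of a curve, say $\{x_2=0\}$. In the first case $p(x_0,\cdot)\equiv0$, and $\sum_{|\alpha|=m}D^\alpha\circ a_\alpha$ annihilates $\delta_{x_0}$. In the second case the coefficient of $D_2^m$ is $x_2a$, and
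$$\sum_{|\alpha|=m,\ \alpha_1>0}a_\alpha D^\alpha+aD_2^m\circ x_2$$
annihilates $\delta(x_2)$. Both cases contradict (c).

2. Otherwise, by (P), $\{p=0\}$ is locally an involutive manifold $Z$ of codimension two. By the second result above, $\xi\,dx$ is a combination of $df$ and $dg$ at all points of $Z$. Then $Z$ is isotropic, so $n=2$ and $Z$ is Lagrangian. This contradicts 1.

3. Sign changes are excluded by (P). By 2, an arc on which $p$ vanishes would be of the kind described in the third result. ∎

To obtain (H1) it remains to exclude *radial points*, that is, zeros of $p$ at which $dp$ is a nonzero complex multiple of $\xi\,dx$. We do this in Section 3.3, which uses the method of Section 3.2 but not its result.

### 3.2 Multiple characteristics

Assume (H1), and let $\varrho=(0,e_n)$ be multiple. We use the subspace $W$, the Gaussian $G$ and the other objects of Lemma B.2.

**Proposition 3.2.** *If $q$ satisfies the hypothesis of Lemma B.2, then $W\ne0$ and $g$ is positive in some direction of $W$.*

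**Proof.** Suppose that $g$ is negative in all directions of $W\setminus0$. This includes the case $W=0$, in which the cutoffs $\chi,\chi_0$ below are $1$ and Step 2 is empty. Put $P_z=P-zD_n^{m-1}$. We show that a matrix element of an inverse of $P_z$ has a pole, although it obeys Cauchy's theorem.

*Step 1: a formal resolvent.* Let $h=\mu^{6d_*+2}$ and
$$Uv(x)=h^{-n/4}e^{ix_n/h}(V_\mu v)(x/\sqrt h).$$
The substitution $x=\sqrt h\,y$ and Taylor's formula turn $h^{m-1}e^{-ix_n/h}P_ze^{ix_n/h}$ into
$$q^w+c_0-z+\sum_{j\ge1}h^{j/2}L_j(z),$$
where $L_j$ has degree at most $j+2$ in $(y,D_y)$. Conjugation by $V_\mu$ costs at most $\mu^{-d_*(j+2)}$ on $L_j$. Hence, asymptotically on $\mathcal S$,
$$h^{m-1}P_zU\sim U\Big(q_0^w+c_0-z+\sum_{k\ge1}\mu^kM_k(z)\Big), \tag{3.2}$$
with $M_k$ polynomial in $y,D_y,z$.

We have $(q_0^w+c_0)G=z_*G$ for some $z_*$, and $q_0^w$ preserves the finite dimensional spaces $\mathcal P_j$. So we can solve recursively for
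$$w=\sum_{k<J}\mu^kw_k(z),\qquad w_0=\frac G{z_*-z},$$
in such a way that the series in (3.2) maps $w$ to $G+O(\mu^J)$. Each $w_k$ is rational in $z$ with values in some $\mathcal P_j$.

Let $\chi(y^+)$ equal $1$ for $|y^+|\le1$ and $0$ for $|y^+|\ge2$. Let $\chi_0(y^+)\ge0$ be nonzero and supported in $|y^+|\le1/4$. For $|z-z_*|\le1$, let $u(z)$ solve $P_z^*u=\phi:=U(\chi_0G)$ as in (3.1). Then $\|u(z)\|_0\le Ch^{-N_0}$.

Fix $J$ with $\mu^Jh^{-N_0}\to0$. Then fix a small square $\Sigma$ centred at $z_*$ whose boundary avoids the poles of $w$. On $\partial\Sigma$,
$$h^{m-1}P_zU(\chi w)=U(\chi G)+Ue+O_{L^2}(\mu^J),$$
where $e$ is bounded in $\mathcal S$ and supported in $1\le|y^+|\le2$. All these functions are negligible away from $x=0$. We show in Step 2 that $\langle Ue,u(z)\rangle$ is negligible. Pairing with $u(z)$ then gives
$$F(z):=h^{1-m}\langle U(\chi G),u(z)\rangle=\frac{\langle G,\chi_0G\rangle}{z_*-z}+o(1)\qquad\text{on }\partial\Sigma. \tag{3.3}$$

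*Step 2: the cutoff error.* Let $r_h=\sqrt h\,\mu^{-d_*}$ and $r\ge r_h$. Conjugate $r^{-2}h^mP_z$ by $e^{ix_n/h}$ and set $x=r\tilde x$. The result is a semiclassical operator with parameter $\hbar=h/r^2\le\mu^{2d_*}$ and principal symbol $p_r$.

Take the sets $\mathcal K,\mathcal O,\Gamma$ of (B.1), with aperture so small that $\operatorname{Im}p_r\le0$ on $\Gamma\cap\{\operatorname{Re}p_r=0\}$ for small $r$. At the scale $r_h$, the coordinate along $W$ is $y^+$, and every other coordinate carries a positive power of $\mu$. Thus $Ue$ is microlocalized in $\mathcal K$ at that scale, and $\phi$ is negligible in $\Gamma$ at all scales $r\ge r_h$.

Let $\mathcal N(r)$ be the left side of (A.1) for $u(z)$ at the scale $r$. Since $\mathcal O\subset2\mathcal K$, Lemma A.1 gives
$$\mathcal N(r)\le C\mathcal N(2r)+O(h^\infty),\qquad r_h\le r\le r_0 .$$
For $r_0\le r\le2r_0$, $\mathcal N(r)$ is negligible by Corollary A.2, because $\varrho+r\Gamma$ contains no multiple characteristics. The $O(\log(1/h))$ iterations cost only a fixed power of $h$. So $\mathcal N(r_h)$ is negligible, and (3.3) follows.

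*Step 3: Cauchy's theorem.* Let $z,z'\in\Sigma$ and $\zeta=\bar z'-\bar z$. Using (3.1), solve
$$P_z^*u_1=D_n^{m-1}u(z),\qquad P_{z'}^*u_2=D_n^{m-1}u_1 .$$
Then $u(z')-u(z)-\zeta u_1-\zeta^2u_2$ is annihilated by $P_{z'}^*$ near $0$. Its $L^2$ norm, like that of $u_2$, is bounded by a fixed power of $1/h$. By (2.1), the same power bounds each of its Sobolev norms near $0$. Since $\|U(\chi G)\|_{-s}=O(h^s)$ for every $s$, we obtain, with a fixed $N_1$,
$$F(z')=F(z)+(z'-z)F_1(z)+O(|z'-z|^2h^{-N_1})+O(h^\infty).$$

Divide $\Sigma$ into squares of side comparable to $h^{N_1+1}$. On the boundary of each, form the midpoint Riemann sum for $\oint F\,dz$. This sum vanishes for affine functions of $z$, and interior edges cancel. The resulting Riemann sum on $\partial\Sigma$ is therefore $O(h)$. By (3.3) it tends to $-2\pi i\langle G,\chi_0G\rangle\ne0$, a contradiction. ∎

**Proof of (H2).** A zero of $q$ at which $d\operatorname{Re}q$ and $d\operatorname{Im}q$ are independent would persist for $p_r$, against Lemma 3.1. So Lemma B.1 applies. After multiplying $P$ by a constant, we are in one of three cases.

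*(i) $q$ depends on two real linear forms and is not a multiple of a real form.* If the two forms Poisson commute, Lemma B.2 applies with $W=0$. Otherwise we take them to be $y_1,\eta_1$, and $q$ has a factor $\eta_1-\lambda y_1$ with $\lambda\notin\mathbb R$. Replacing $P$ by $P^*$ if necessary, we have $\operatorname{Im}\lambda>0$. Then $q$ vanishes on the strictly positive plane $\{\eta_1=\lambda y_1,\ \eta_j=iy_j\text{ for }j>1\}$, and again $W=0$. Both possibilities contradict Proposition 3.2.

*(ii) $\operatorname{Im}q\le0$, and $q$ is neither as in (i) nor a multiple of a real form.* Suppose that $\operatorname{Im}q$ vanished on the hypersurface $\{\operatorname{Re}q=0\}$ near a point of $W\setminus0$. Then $\operatorname{Im}q=-l^2$ and $\operatorname{Re}q=ll'$ with real linear forms $l,l'$, which is excluded. So $g$ is negative in every direction of $W\setminus0$, again contradicting Proposition 3.2.

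*(iii) $q$ is real, possibly zero.* Now $W$ is the unstable subspace of $H_q$. By Proposition 3.2 for $P$ and for $P^*$, $g$ takes both signs on $W\setminus0$. The sign is locally constant, so $W$ is a line whose two halves carry opposite signs. The same argument for $-P$ applies to the stable subspace. These two lines span an invariant symplectic plane, so (S) holds. Lemma 2.3 gives (H2). ∎

### 3.3 Radial points

Suppose that $\varrho=(0,e_n)$ is radial, normalized so that $dp(\varrho)=-dx_n$. By Lemma 3.1, $n\ge2$. In $\xi_n>0$ we use the symplectic coordinates
$$s=\log\xi_n,\qquad\sigma=-x_n\xi_n-\tfrac12x'\cdot\xi',\qquad Y=(\xi_n^{1/2}x',\,\xi_n^{-1/2}\xi').$$
In place of (2.2) we put
$$p_r=r^{-2}p(rx',r^2x_n,r\xi',\xi_n),\qquad p_0=\xi_n^{m-1}\big(\sigma+q(Y)\big),$$
which defines a quadratic form $q$.

*Step 1: the sign of $g$.* Parametrize $\{f=0\}$ modulo dilations by $(x',\xi'/\xi_n)$. The projection of $H_f$ has linearization $H_{\operatorname{Re}q}-\frac12I$ at $0$. Its rank is at least $n-1$, because the spectrum of $H_{\operatorname{Re}q}$ is symmetric. So the zero set $\mathcal R$ of the projected field lies in a submanifold of codimension $n-1$.

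By Lemma 3.1 the sign of $g$ is locally constant off $\mathcal R$. If it is not constant near $\varrho$, then $n=2$ and $\mathcal R$ is a curve on which $g=0$. The form $\xi\,dx$ vanishes on the cone over $\mathcal R$, since it is a multiple of $df$ there. This cone is then Lagrangian, against Lemma 3.1.

Replacing $P$ by $P^*$ if necessary, we therefore have $g\le0$ on $\{f=0\}$ near the ray through $\varrho$. In particular $\operatorname{Im}q\le0$, and Lemma B.2 applies to $q$.

*Step 2: a formal solution.* The isometry
$$\mathcal Tv(x)=(2\pi)^{-1/2}\int e^{ie^sx_n+(n+1)s/4}\,v(s,e^{s/2}x')\,ds$$
quantizes the coordinates $(s,\sigma,Y)$. It transforms $x',D',D_n,x_n$ into
$$e^{-s/2}y,\qquad e^{s/2}D_y,\qquad e^s,\qquad -e^{-s}\big(D_s+\tfrac12y\cdot D_y+\mathrm{const}\big).$$
Let $h=\mu^{6d_*+2}=e^{-L}$ and $U=\mathcal TV_\mu$. As in (3.2), for $s\ge L$,
$$PU\sim Ue^{(m-1)s}\Big(D_s+q_0^w+c_0+\sum_{k\ge1}\mu^kM_k\Big),$$
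with $M_k$ polynomial in $y,D_y,D_s$ and $e^{-(s-L)/2}$.

Define $z_*$ as before. Starting from $w_0=e^{-iz_*s}G$, we find $w=\sum_{k<J}\mu^kw_k$ that is annihilated by this series up to order $\mu^J$. Each transport equation is a constant coefficient system in some $\mathcal P_j$. We can therefore take $e^{iz_*s}w_k$ polynomial in $s-L$ and $e^{-(s-L)/2}$.

*Step 3: the pairing.* Put $c_*=|z_*|+1$, and let $1<N_1<N_2$ be chosen below. Let $\vartheta(s)$ be supported in $[L,N_2L]$ and equal to $1$ on $[L+1,N_2L-1]$, with bounded derivatives. With $\chi,\chi_0$ as before and a nonzero $\vartheta_0\ge0$ in $C_0^\infty(\mathbb R)$, set
$$v=U(\vartheta\chi w),\qquad\phi=U\big((\vartheta_0\chi_0w_0)(s-N_1L,y)\big).$$
Then $|\langle v,\phi\rangle|\ge h^{c_*N_1}$ for small $h$, and $\|\phi\|_j=O(h^{-jN_1})$ for all real $j$.

Solve $P^*u=\phi$ by (3.1), with $k=c_*+1$. Up to a negligible term, $\langle v,\phi\rangle=\langle Pv,u\rangle$. We get a contradiction by showing that each of the four parts of $Pv$ contributes $o(h^{c_*N_1})$.

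* The part due to $\vartheta'$ near $s=L$ is $O(h^{-K-m-c_*})$ in $H^K$, while $\|u\|_{-K}=O(h^{(c_*+1)N_1})$. We fix $N_1>K+m+c_*$.
* The part due to $\vartheta'$ near $s=N_2L$ is $O(h^{N_2})$ in $H^{-j}$ for $j=m+c_*+1$, while $\|u\|_j=O(h^{-K_jN_1})$. We fix $N_2$ large.
* The remainder of the series is $O(\mu^Jh^{-(m+c_*)N_2})$ in $L^2$. We fix $J$ large.
* The part due to $d\chi$ is treated in Step 4.

*Step 4: the cutoff error.* For $s_0\ge L$ and $R\ge R_0:=\mu^{-d_*}$, put $r=Re^{-s_0/2}$. The substitution $x=(r\tilde x',r^2\tilde x_n)$ turns $e^{-ms_0}r^{-2}P$ into a semiclassical operator with parameter $R^{-2}$ and principal symbol $p_r$. The new coordinates are $(\tilde s,\tilde\sigma,\tilde Y)=(s-s_0,\sigma/R^2,Y/R)$.

On $\{\operatorname{Re}p_0=0\}$ the Hamilton field of $\operatorname{Re}p_0$ is a positive multiple of $\partial_{\tilde s}+H_{\operatorname{Re}q}$. For large $j_0$ and $C_1$, Lemma A.1 therefore applies to the sets
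$$\{0\le\tilde s\le1,\ |\tilde\sigma|\le C_1,\ \tilde Y\in\mathcal K\},\qquad\{0<\tilde s<j_0,\ |\tilde\sigma|<C_1,\ \tilde Y\in\mathcal O\},$$
inside a bounded region where $\tilde Y\in\Gamma$. In that region $\phi$ is negligible. Let $\mathcal N(s_0,R)$ be the left side of (A.1) for $u$. For $r\le r_0$ we get
$$\mathcal N(s_0,R)\le C_2\max_{0\le j<j_0}\mathcal N(s_0+j,2R)+O(h^\infty).$$

Iterate until $r>r_0$ or $s_0\ge N_3L$. This takes at most $N_3L$ steps, and so costs a factor $h^{-N_3\log C_2}$. There are two ways to stop.

* If $r>r_0$, then $r\le 2r_0$, and we are at frequency at least $c/h$ in a fixed closed cone disjoint from the ray through $\varrho$. Off that ray $\phi$ is microlocally bounded in $C^\infty$. By the microhypoellipticity of $P^*$ and the closed graph theorem, so is $u$. Hence $\mathcal N$ is negligible.
* If $s_0\ge N_3L$, then $\mathcal N=O(h^{jN_3-K_jN_1})$ for every $j$.

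Choose $j>\log C_2+1$, and then $N_3$ arbitrarily large. It follows that $\mathcal N(s_0,R_0)$ is negligible for $L\le s_0\le N_2L$.

The part of $Pv$ due to $d\chi$ is a sum of $O(L)$ polynomially bounded terms. Each is microlocalized in the first of the two sets above, for $R=R_0$ and one such $s_0$. Its contribution is therefore negligible.

Thus there are no radial points, (H1) holds, and Theorem 2.1 is proved. ∎

**Remark 3.3.** Lemma 2.2 and Section 3.2 use only hypoellipticity and (H1), since (H1) itself implies assertion 2 of Lemma 3.1. So if (H1) holds, for instance if all characteristics are multiple, then (H2) is also necessary and sufficient for $P+Q$ to be hypoelliptic in the ordinary sense for all $Q\in\Psi^{m-1}$.

## 4. Some model operators

### 4.1 Second order operators in the plane

**Proposition 4.1.** *Let $a(t,x),b(t,x)\ge0$ be smooth, with $b=0$ wherever $a=0$. Then*
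$$P=(D_t+iaD_x)^2-bD_x^2$$
*is hypoelliptic for all lower order terms in $\Psi^1$ if and only if $\partial_t^2b>0$ on $\{a=0\}$.*

**Proof.** The characteristic set is $\{\tau=a=0\}$. It consists of multiple points, so (H1) holds. At such a point $q=\tau^2-\xi_0^2b_2$, where $b_2\ge0$ is the quadratic part of $b$. The field $H_q$ has a nonzero real eigenvalue if $\partial_t^2b>0$, and is nilpotent otherwise. Moreover $g\,\partial_\tau f=4a\tau^2\xi$ has locally constant sign. Apply Theorem 2.1 and Remark 3.3. ∎

This covers (1.1). It also covers $a=b=t^2+x^2$, where the principal symbol has no smooth factorization.

### 4.2 A large loss of derivatives

**Proposition 4.2.** *Let $Q=i(2k+1)D_x$ with $k\in\mathbb N$. If the operator (1.1) satisfies $(\mathrm{He})_\gamma$ at every point, then $\gamma\ge k/6+13/12$.*

**Proof.** Call this operator $P_k$. There is a polynomial $H$ of degree $k$ such that $\varphi=e^{iy^2/2}H$ solves $(D_y^2-y^2+i(2k+1))\varphi=0$. Let $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$, and put
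$$U_\xi(t)=e^{\xi t^3/3}(\chi\varphi)(\sqrt\xi\,t).$$
Then $\|P_k(t,D_t,\xi)U_\xi\|\le C\xi^{3/4}$. The region $t\approx-\xi^{-1/3}$ gives $\|U_\xi\|\ge c\,\xi^{(k-1)/6}$.

For $0\ne\vartheta\in C_0^\infty(1,2)$, let $u_\lambda=\int e^{ix\xi}\vartheta(\xi/\lambda)U_\xi\,d\xi$. This function is $O(\lambda^{-\infty})$ away from the origin, and $\|u_\lambda\|_s\approx\lambda^s\|u_\lambda\|_0$. By the closed graph theorem, $(\mathrm{He})_\gamma$ gives
$$\|u\|_{2-\gamma}\le C(\|P_ku\|_0+\|u\|_{1-\gamma})$$
for $u$ supported in a fixed compact set. Letting $\lambda\to\infty$ yields $2-\gamma+(k-1)/6\le3/4$. ∎

### 4.3 An example in every dimension

For $n\ge2$, let $R=\xi_1^2+\dots+\xi_{n-1}^2+x_1^2\xi_n^2$ and
$$p=(\xi_1\xi_n+iR)^2-x_1^2\xi_n^4 .$$
The characteristic set is $\{R=0\}$, and all its points are multiple. At $\xi_n=\pm1$ we have $q=\xi_1^2-x_1^2$, and $g\,\partial_{\xi_1}f=4\xi_1^2\xi_nR(\xi_n^2-2R)$ has locally constant sign. So (H1) and (H2) hold.

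## Appendix I. Propagation estimates

We use the following estimate [5, Thm. E.47], applied to the adjoint. Let $P_\hbar$ be a semiclassical operator with principal symbol $a$. Suppose that $\operatorname{Im}a\le0$ near a compact integral curve of $H_{\operatorname{Re}a}$ running from $X_0$ to $X_1$. If $B$ is elliptic at $X_1$ and $B_1$ is elliptic on the curve, then for some $A$ elliptic at $X_0$ and all $N$,
$$\|Av\|\le C\|Bv\|+C\hbar^{-1}\|B_1P_\hbar^*v\|+C_N\hbar^N\|v\|. \tag{A.1}$$
If $a(X_1)\ne0$, the term $\|Bv\|$ can be omitted by ellipticity. The proof uses an escape function built in a flow box. The constants are therefore locally uniform when $a$ depends smoothly on a parameter and the lower order terms are bounded.

**Lemma A.1.** *Let the principal symbol $p_r=f_r+ig_r$ depend smoothly on $r\ge0$. Suppose that, in an open set $\Gamma$, $df_0\ne0$ and $g_r\le0$ on $\{f_r=0\}$. Let $\mathcal K\subset\Gamma$ be compact and $\mathcal O\subset\Gamma$ open. Suppose that the forward $H_{f_0}$-trajectory of each point of $\mathcal K$ reaches $\mathcal O\cup\{p_0\ne0\}$ within $\Gamma$.*

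*Then (A.1) holds uniformly for small $r$, with $A$ elliptic on $\mathcal K$, with $A,B_1$ compactly microsupported in $\Gamma$, and with $B$ compactly microsupported in $\mathcal O$.*

**Proof.** On compact subsets of $\Gamma$ there is a smooth real $\lambda_r$ with $g_r-\lambda_rf_r\le0$. Near $\{f_0=0\}$, use $f_r$ as a coordinate and write $g_r=g_r|_{f_r=0}+\lambda_rf_r$. Elsewhere take $\lambda_r=g_r/f_r$, and patch with a partition of unity.

Then $a_r=(1-i\lambda_r)p_r$ has $\operatorname{Im}a_r\le0$. At a zero of $p_0$ we have $d\operatorname{Im}a_0=0$, hence $da_0=(1+\lambda_0^2)df_0$. So the oriented trajectories of $H_{\operatorname{Re}a_0}$ and $H_{f_0}$ agree as long as either stays in $\{p_0=0\}$. The hypothesis on trajectories therefore holds for $\operatorname{Re}a_0$. Apply (A.1) after multiplication by the elliptic factor, and cover $\mathcal K$ by finitely many neighbourhoods. ∎

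**Corollary A.2.** *Assume (H1) near $\varrho$, and suppose that $\varrho$ is not a multiple characteristic. If $v$ is polynomially bounded in $1/h$ and $h^m(P+Q)v=O(h^s)$ at $\varrho$, then $v=O(h^{s-1})$ at $\varrho$. The same holds for $(P+Q)^*$.*

**Proof.** At elliptic points this is standard. Otherwise multiply $p$ by a constant so that $df\ne0$ and $g\le0$ on $\{f=0\}$ near $\varrho$. By (H1), Lemma A.1 applies with $\mathcal K=\{\varrho\}$, $\mathcal O=\emptyset$ and $\Gamma$ arbitrarily small. This proves the statement for the adjoint, and (H1) is invariant under conjugation. ∎

## Appendix II. Quadratic forms

**Lemma B.1.** *Let $q$ be a complex quadratic form on a real vector space. Suppose that $d\operatorname{Re}q$ and $d\operatorname{Im}q$ are dependent at every real zero of $q$. Then either $\operatorname{Im}(cq)\le0$ for some $c\ne0$, or $q$ depends on only two real linear forms.*

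**Proof.** Suppose neither holds, and divide out the common kernel of $q_1=\operatorname{Re}q$ and $q_2=\operatorname{Im}q$. In dimension at least three, two real forms without a common nontrivial zero have a definite combination [4]. So $q(v)=0$ for some $v\ne0$.

After multiplying $q$ by a constant, we have $v\in\ker q_1$ and $l:=q_2(v,\cdot)\ne0$. The form $q_1$ is indefinite, so its regular zeros do not lie in a hyperplane. Choose one of them, $X$, with $l(X)\ne0$. For a suitable real $s$, $X+sv$ is a zero of $q$. At that point $dq_1\ne0$, $\partial_vq_1=0$ and $\partial_vq_2\ne0$, a contradiction. ∎

Let $q$ now be defined on a symplectic space, with $\operatorname{Im}q\le0$. Let $S$ be the space of real points whose $H_{\operatorname{Re}q}$-trajectory stays in $\ker\operatorname{Im}q$. This is the singular space of Hitrik and Pravda-Starov [7]. On $S$ we have $H_q=H_{\operatorname{Re}q}$.

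Write $S=W\oplus S'$, where the eigenvalues of $H_q$ have positive real part on $W$ and nonpositive real part on $S'$. Then $q=0$ and $d\operatorname{Re}q\ne0$ on $W\setminus0$.

Choose a complement $S''$ of $S$. Choose Euclidean norms such that, for some $\delta>0$ and all $t\ge0$, the flow expands $W$ by at least $e^{2\delta t}$ and $S'$ by at most $e^{\delta t}$. With $\mathcal C_\epsilon=\{|X_{S'}|+|X_{S''}|<\epsilon|X_W|\}$, put
$$\begin{aligned}
\mathcal K&=\overline{\mathcal C_\epsilon}\cap\{1\le|X_W|\le2\},\\
\mathcal O&=\mathcal C_\epsilon\cap\{2<|X_W|<4\},\\
\Gamma&=\mathcal C_{2\epsilon}\cap\{\tfrac12<|X_W|<5\}.
\end{aligned} \tag{B.1}$$
A point of $\mathcal K\cap S$ reaches $\mathcal O$ within $\Gamma$ in bounded time. By analyticity, a point of $\mathcal K\setminus S$ meets $\{\operatorname{Im}q\ne0\}$ at arbitrarily small positive times. So these sets satisfy the hypothesis on trajectories in Lemma A.1.

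We call a complex Lagrangian plane *strictly positive* if it has the form $\{\eta=By\}$ with $\operatorname{Im}B>0$.

**Lemma B.2.** *Assume one of the following.*

* *$\operatorname{Im}q\le0$, and $W$ is as above.*
* *$q$ vanishes on a strictly positive Lagrangian plane, or depends only on Poisson commuting real linear forms. In these cases put $W=0$.*

*Then there are real linear symplectic coordinates $(y,\eta)$, with $y=(y^+,y'')$ and $W=\{y''=\eta=0\}$, integers $d_i\ge0$ and $d_*\ge1$, and a Gaussian $G=e^{iBy''\cdot y''/2}$ with $\operatorname{Im}B>0$, such that:*

1. *$d_i=d_*$ for the variables $y^+$, and $d_i<d_*$ for the others;*
2. *$q(\mu^{-d_i}y_i,\mu^{d_i}\eta_i)$ is a polynomial in $\mu$, with constant term $q_0$;*
3. *$q_0^w(y,D_y)$ preserves each space $\mathcal P_j=\{\pi G:\pi\in\mathbb C[y],\ \deg\pi\le j\}$.*

We denote by $V_\mu$ a metaplectic operator that implements this change of coordinates followed by this scaling. Thus $V_\mu^{-1}q^wV_\mu$ has the Weyl symbol in 2.

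**Proof.** We first find a nonnegative Lagrangian plane $\Lambda$ on which $q$ vanishes. We require that its space $E$ of real points be $H_q$-invariant and split as $E=W\oplus E_0$, with purely imaginary eigenvalues on $E_0$. In the second case of the statement, take the given plane, or $\{\eta=0\}$ when $q=q(\eta)$.

In the first case, perturb $q$ to $q-i\epsilon|X|^2$. The generalized eigenspaces of its Hamilton field for the eigenvalues with positive real part span a strictly positive Lagrangian plane, on which the form vanishes [18, §3]. Let $\Lambda$ be a limit of these planes as $\epsilon\to0$.

Then $\Lambda$ is nonnegative and $H_q$-invariant, $q|_\Lambda=0$, and the eigenvalues on $\Lambda$ have nonnegative real part. Taking symplectic orthogonals shows that $\Lambda$ contains all generalized eigenspaces of $H_q$ with positive real part. In particular $W\subset E$. On $E$ we have $\operatorname{Im}q=0$, hence $d\operatorname{Im}q=0$. So $H_q$ is real on $E$, and $E$ is an invariant subspace of $S$. This gives the splitting.

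Choose coordinates $y=(y^+,y^0,y')$ in which $W$ and $E_0$ are the $y^+$-space and the $y^0$-space. By invariance,
$$q=A_+y^+\cdot\eta^++A_0y^0\cdot\eta^0+q'(y',\eta')+q'',$$
where each monomial of $q''$ contains a factor $\eta^+$ or $\eta^0$ and no factor $y^+$ or $y^0$. The form $q'$ vanishes on the strictly positive plane $\Lambda/E_{\mathbb C}=\{\eta'=B'y'\}$.

By the real Jordan form, we may take $A_0$ block upper triangular, with skew-symmetric block diagonal part $A_0'$. Choose the weights as follows: $d_i=0$ on $y'$; on $y^0$, positive, constant on each block and strictly decreasing from one block to the next; and on $y^+$, a still larger value $d_*$. Then
$$q_0=A_+y^+\cdot\eta^++A_0'y^0\cdot\eta^0+q'.$$
This form vanishes on $\{\eta^+=0,\ \eta^0=iy^0,\ \eta'=B'y'\}$. Put $G=e^{-|y^0|^2/2+iB'y'\cdot y'/2}$. The operator $G^{-1}q_0^wG$ then has no term that is purely quadratic in $y$, so it does not raise the degree of polynomials. ∎
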